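\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\RR{{\mathbb R}}
\def\FF{{\mathbb F}}
\def\RP{{\mathbb{RP}}}
\def\Acal{\mathcal A}
\def\Bcal{\mathcal B}
\def\Ccal{\mathcal C}
\def\Ecal{\mathcal E}
\def\Fcal{\mathcal F}
\def\Ncal{\mathcal N}
\def\Pcal{\mathcal P}
\def\core{\Omega_{\rm b}}
\def\vol{\operatorname{vol}}
\def\GL{\operatorname{GL}}
\def\End{\operatorname{End}}
\def\Diag{\operatorname{Diag}}

\begin{document}
\title{The topology of properly convex manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose $\Omega\subset\RP^n$ is properly convex and $\Gamma$ is a discrete group of projective automorphisms of $\Omega$ with finite covolume. Then $\Omega/\Gamma$ is the interior of a compact orbifold, so $\Gamma$ is finitely presented. Nothing is assumed about the boundary of $\Omega$.

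Suppose also that $\Omega$ is indecomposable, or that $\Gamma$ has no non-trivial normal abelian subgroup. Then the number of generators of $\Gamma$, and its Betti numbers, are at most a constant times the covolume. The constant depends only on $n$. In particular the covolume has a positive lower bound in each dimension.
\end{abstract}
\maketitle

Let $\Omega\subset\RP^n$ be a properly convex open set and $\Gamma$ a discrete group of projective automorphisms of $\Omega$. The {\em properly convex orbifold} $M=\Omega/\Gamma$ has a volume, given by the Busemann measure of the Hilbert metric. We ask whether finite volume forces $M$ to have finite topology.

The answer is yes for surfaces, by Marquis \cite{Mar1}, and for strictly convex manifolds, by Cooper, Long and Tillmann \cite{CLT}; see also Crampon and Marquis \cite{CM}. When $\Omega$ is symmetric it follows from the theory of lattices, see \cite{BGS}. There are many finite-volume examples of none of these kinds \cite{BM}. For general $\Omega$, as far as we know, it was open whether $\Gamma$ is even finitely generated. Background can be found in the survey \cite{Mar2}.

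\begin{theorem}\label{tame}
Suppose $M=\Omega/\Gamma$ is a properly convex orbifold of finite volume. Then $M$ is diffeomorphic to the interior of a compact orbifold with (possibly empty) boundary. In particular $M$ has finitely many ends and $\Gamma$ is finitely presented.
\end{theorem}

For Riemannian manifolds with curvature in $[-1,0]$ the corresponding statement is false, as Gromov's infinite graph manifolds show \cite{Gro}.

Call an element of $\Gamma$ a {\em Clifford element} if it fixes every extreme point of $\overline\Omega$. These elements form a normal abelian subgroup. It is trivial if $\Omega$ is {\em indecomposable}, meaning that the cone over $\Omega$ is not a direct sum of two cones.

\begin{theorem}\label{linear}
For each $n$ there is $c>0$ with the following property. Suppose $M=\Omega/\Gamma$ is a properly convex $n$-orbifold of finite volume, and $\Gamma$ has no non-trivial Clifford element. Then:
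\begin{enumerate}
\item $\Gamma$ is generated by at most $c\cdot\vol(M)$ elements;
\item $\dim H_i(\Gamma;\FF)\le c\cdot\vol(M)$ for every field $\FF$ and every $i\le n$;
\item $\vol(M)\ge 1/c$, and if $\Gamma$ is torsion-free then $M$ contains an embedded ball of radius $1/c$.
\end{enumerate}
\end{theorem}

The hypothesis cannot be dropped. Take the holonomy of a closed hyperbolic surface in $\GL(3,\RR)\subset\GL(4,\RR)$ and adjoin $\Diag(\lambda,\lambda,\lambda,\lambda^{-3})$. This gives properly convex structures on the product of the surface with a circle, and their volume tends to $0$ as $\lambda\to1$.

Both theorems rest on an estimate (\ref{box}) that resembles the {\em box estimate} of Cooper and Tillmann \cite{CT}. They normalize a domain by its centroid and inertia tensor, and bound the whole matrix of an automorphism by one number read off at the center. That number survives a diagonal rescaling, however large. They deduce that certain sets of holonomies are closed.

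\medskip
{\em Sketch Proof}. We first estimate automorphisms near the identity. In coordinates normalized at $x$, the distance from $\gamma$ to the identity matrix is comparable to a number $|\gamma|_x$ that depends only on how far $x$ is moved and on the eigenvalues of $\gamma$. To move $x$ we use the matrices
$$e^{t\beta}=1+t\beta+t^2\beta^2/2+\cdots,\qquad \beta\in\Gamma,\quad t\ge0.$$
Here it is the group element itself that is exponentiated. These matrices map $\Omega$ into itself. If $\gamma$ commutes with $\beta$, then moving $x$ by $e^{t\beta}$ does not increase $|\gamma|_x$, however large $t$ is.

Unless $\beta$ is a Clifford element, $e^{t\beta}$ strictly decreases volume. Since $\vol(M)$ is finite, running these flows backwards takes almost every point to the thick part, which is compact. Running them forwards from a point produces an increasing chain of commutative algebras generated by small elements. If no unipotent appears, then the last algebra does not depend on the choices made. So the number of such algebras is controlled by the volume of the thick part.

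Finally we combine the flows into one vector field on $M$. Every bounded orbit gives one of these algebras, so the bounded orbits fill a compact set. The rest of $M$ is a product. The algebras also index a cover of the compact set, and the nerve of this cover gives (\ref{linear}).\qed

\medskip
For locally symmetric spaces, part (1) of (\ref{linear}) is due to Gelander \cite{Gel}, part (2) to Gromov \cite{BGS} for manifolds and to Samet \cite{Sam} for rational Betti numbers of orbifolds, and part (3) to Kazhdan and Margulis \cite{KM}. The plan of moving the base point so that all small elements grow comes from these works. They use the Lie group or the convexity of Riemannian displacement functions to do so, and the matrices $e^{t\beta}$ are our substitute. We also use Zassenhaus's commutator argument, and an argument of Eskin, Mozes and Oh \cite{EMO}.

\section{Box Estimate}

Let $V=\RR^{n+1}$ and let $C\subset V$ be one of the two open convex cones over $\Omega$. We lift $\Gamma$ to a group of matrices of determinant $\pm1$ that preserve $C$. The same letter denotes a point of $C$ and its image in $\Omega$. Write $v\le w$ if $w-v\in\overline C$. The Hilbert metric is
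$$d(x,y)=\inf\{\log(b/a):\ a,b>0,\ \ ax\le y\le bx\}.$$
A linear map $A$ is {\em positive} if $A(C)\subset C$. A positive map preserves $\le$, so it does not increase $d$, as in \cite{Bir}.

The {\em box} at $x\in C$ is $\{v:-x\le v\le x\}$. It is the unit ball of a norm $\|\cdot\|_x$. The operator norm is also written $\|\cdot\|_x$, and satisfies $\|A\|_y\le e^{d(x,y)}\|A\|_x$.

For $\gamma\in\Gamma$ let $r(\gamma)$ be the maximum of $|\log\lambda|$ over the complex eigenvalues $\lambda$ of $\gamma$, using the principal logarithm. Thus $r(\gamma)=0$ if and only if $\gamma$ is unipotent. The {\em size} of $\gamma$ at $x$ is
$$|\gamma|_x=\max\{d(x,\gamma x),\ r(\gamma)\}.$$
It is continuous in $x$, and $|g\gamma g^{-1}|_{gx}=|\gamma|_x$ for $g\in\Gamma$.

\begin{lemma}[box estimate]\label{box}
There is $c_0=c_0(n)\ge 2$ such that for all $\gamma\in\Gamma$ and $x\in C$:
\begin{enumerate}
\item $\|\gamma^{\pm1}\|_x\le e^{d(x,\gamma x)}$;
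\item if $|\gamma|_x\le1$ then $\|\gamma-1\|_x\le c_0|\gamma|_x$;
\item if $\|\gamma-1\|_x\le1/2$ then $|\gamma|_x\le c_0\|\gamma-1\|_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $t=d(x,\gamma x)$, so that $ax\le\gamma x\le bx$ with $b/a=e^t$. Now $\gamma$ sends the box at $x$ to the box at $\gamma x$ and preserves Lebesgue measure. Hence $a\le1\le b$, and each of the two boxes lies in $e^t$ times the other. This gives (1).

For $\xi\in V^*$ let $Q_x(\xi)$ be the average of $\xi^2$ over the box at $x$, and let $q_x$ be the dual inner product on $V$. In a $q_x$-orthonormal basis the box has centroid $0$ and identity covariance. By John's theorem the norm of $q_x$ and $\|\cdot\|_x$ agree up to a factor depending only on $n$; compare \cite[\S1]{CT}. The inclusions between the boxes show that $Q_{\gamma x}/Q_x$ lies between $e^{-(2n+4)t}$ and $e^{(2n+4)t}$. Also $\gamma$ is an isometry from $q_x$ to $q_{\gamma x}$. So the singular values of $\gamma$ with respect to $q_x$ are $e^{s_i}$, where $|s_i|\le(n+2)t$ and $\sum s_i=0$.

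In a suitable unitary basis $\gamma=\Diag(\lambda_1,\dots,\lambda_{n+1})+U$ with $U$ strictly upper triangular. Since $\prod|\lambda_i|=1$ we have $\sum|\lambda_i|^2\ge n+1$. Therefore, for $t\le1$,
$$\sum|U_{ij}|^2=\sum e^{2s_i}-\sum|\lambda_i|^2\le\sum(e^{2s_i}-1-2s_i)=O(t^2).$$
Moreover $|\lambda_i-1|\le2r(\gamma)$ when $r(\gamma)\le1$. This gives (2).

If $\|\gamma-1\|_x=a\le1/2$, then $(1-a)x\le\gamma x\le(1+a)x$ and $|\lambda_i-1|\le a$. This gives (3).
\end{proof}

In particular only the identity has size $0$. Size is more useful than $\|\gamma-1\|_x$ because of the following, in which there is no bound on $A$.

\begin{lemma}\label{mono}
If $A$ is positive and commutes with $\gamma$, then $|\gamma|_{Ax}\le|\gamma|_x$.
\end{lemma}
\begin{proof} We have $d(Ax,\gamma Ax)=d(Ax,A\gamma x)\le d(x,\gamma x)$. \end{proof}

We write $[\alpha,\beta]=\alpha^{-1}\beta^{-1}\alpha\beta$.

\begin{lemma}\label{comm}
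There are $\epsilon_0\in(0,1/2)$ and $K>1$, depending only on $n$, with the following properties. Suppose $\Gamma'$ is a subgroup of $\Gamma$, and $\alpha,\beta\in\Gamma'$ have size at most $2\epsilon_0$ at $x$.
\begin{enumerate}
\item If $d(x,y)\le1$ then $|\alpha|_y\le K|\alpha|_x$.
\item If $[\alpha,\beta]\ne1$, then there is a unipotent $u\in\Gamma'\setminus\{1\}$ with
$$|u|_x\le\tfrac1{10}\min\{|\alpha|_x,|\beta|_x\}$$
that commutes with every element of $\Gamma'$ of size at most $2\epsilon_0$ at $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For small $\epsilon_0$, part (1) follows from (\ref{box}) with $K=ec_0^2$. Also
$$\|[\alpha,\beta]-1\|_x\le2e^2\|\alpha-1\|_x\|\beta-1\|_x.$$
So for small $\epsilon_0$ we have $|[\alpha,\beta]|_x\le\frac1{10}\min\{|\alpha|_x,|\beta|_x\}$.

The set $S$ of elements of $\Gamma'$ of size at most $2\epsilon_0$ at $x$ is finite. Among the non-trivial commutators of two elements of $S$, let $u=[\alpha',\beta']$ have least size. Then $u\in S$, and $u$ satisfies the stated bound. For $\gamma\in S$ the commutator $[u,\gamma]$ is smaller than $u$, so it is trivial. In particular $\alpha'$ and $\beta'$ preserve each generalized eigenspace of $u$, so $u$ has determinant $1$ on it. Hence every eigenvalue of $u$ is a root of unity of order at most $n+1$. If $2\epsilon_0<2\pi/(n+1)$ they all equal $1$.
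\end{proof}

Let $C^*\subset V^*$ be the closed dual cone, and let $\varphi(x)=\int_{C^*}e^{-\xi(x)}d\xi$ be the characteristic function of $C$, see \cite{Vin}. The measure $\varphi(x)dx$ is invariant under $\Gamma$ and under dilations, so it induces a $\Gamma$-invariant measure on $\Omega$. Benz\'ecri's theorem \cite{Benz} says that pointed properly convex domains form a compact space modulo projective maps. We use three standard consequences.
\begin{itemize}
\item The measure just defined and the Busemann measure agree up to a factor bounded in terms of $n$. From now on $\vol$ denotes the former.
\item The volume of a ball of radius $\rho$ has a positive lower bound depending only on $n$ and $\rho$.
\item The cardinality of a $\rho$-separated subset of a ball of radius $1$ is bounded in terms of $n$ and $\rho$.
\end{itemize}

{\em For the rest of the paper $\vol(M)<\infty$.} Define
$$s(x)=\min\bigl(\{1\}\cup\{|\gamma|_x:\ 1\ne\gamma\in\Gamma\}\bigr).$$
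This is a positive continuous function on $M$.

\begin{lemma}[thick part]\label{thick}
Given $\eta,\rho\in(0,1]$ there is $c=c(n,\eta,\rho)$ such that:
\begin{enumerate}
\item if $s(x)\ge\eta$, then at most $c$ elements of $\Gamma$ satisfy $d(x,\gamma x)\le1$;
\item a $\rho$-separated subset of $\{s\ge\eta\}\subset M$ has at most $c\cdot\vol(M)$ points.
\end{enumerate}
In particular $\{s\ge\eta\}\subset M$ is compact.
\end{lemma}
\begin{proof}
By (\ref{box}) the elements in (1) lie in the ball of radius $e$ in $(\End V,\|\cdot\|_x)$, and are at least $\eta/(ec_0)$ apart. This proves (1). Hence the ball in $M$ of radius $\rho/2$ about such a point has volume bounded below, which proves (2). Thus $\{s\ge\eta\}$ is totally bounded, and it is closed in the complete space $M$.
\end{proof}

\section{Averaging}

If $\beta\in\Gamma$ and $t\ge0$, then $e^{t\beta}x\ge x$ for all $x\in C$, so $e^{t\beta}$ is positive. Projectively $e^{t\beta}x$ is an average of the points $\beta^kx$ with Poisson weights. After a long time this average is moved about as little as the eigenvalues of $\beta$ allow.

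\begin{lemma}\label{poisson}
If $\beta\in\Gamma$ and $x\in C$, then $\limsup_{t\to\infty}|\beta|_{e^{t\beta}x}\le2r(\beta)$.
\end{lemma}
\begin{proof}
Fix $r(\beta)<a<b<c$. By the spectral radius formula there is $L$ with $\|\beta^k\|_x\le Le^{a|k|}$ for all integers $k$. Hence $\beta^kx\le Le^{a|k-m|}\beta^mx$ for all $k,m$. Set $v_k=t^k\beta^kx/k!$, so that
$$y=e^{t\beta}x=\sum_{k\ge0}v_k,\qquad \beta y=\sum_{k\ge0}(k/t)\,v_k.$$
Suppose $k\ge m=\lceil e^bt\rceil$, or $k\le m=\lfloor e^{-b}t\rfloor$. In both cases $t^k/k!\le e^{-b|k-m|}\,t^m/m!$, and so
$$v_k\le Le^{-(b-a)|k-m|}v_m\le Le^{-(b-a)|k-m|}y.$$
Thus the terms with $k/t\notin[e^{-c},e^c]$ contribute at most $o(1)y$ to each of the two sums as $t\to\infty$. It follows that $(e^{-c}-o(1))y\le\beta y\le(e^c+o(1))y$. Now let $c\to r(\beta)$.
\end{proof}

\begin{lemma}\label{shrink}
If $\beta\in\Gamma$ is not a Clifford element, then the Jacobian of $e^\beta:\Omega\to\Omega$ with respect to $\vol$ is less than $1$ at every point.
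\end{lemma}
\begin{proof}
Set $A=e^\beta$. The Jacobian is $|\det A|\,\varphi(Ax)/\varphi(x)$, and
$$|\det A|\,\varphi(Ax)=\int_{A^*C^*}e^{-\xi(x)}d\xi .$$
Since $A^*C^*\subset C^*$, the Jacobian is less than $1$ unless $AC=C$.

Suppose $AC=C$. For $0\le t\le1$ we have $C=e^{t\beta}e^{(1-t)\beta}C\subset e^{t\beta}C\subset C$. So $e^{t\beta}C=C$ for all real $t$. If $v\in\overline C$ and $\xi\in C^*$ satisfy $\xi(v)=0$, then $\xi(e^{t\beta}v)$ has a minimum at $t=0$, and so $\xi(\beta v)=0$. Hence $\beta$ fixes every exposed point of $\overline\Omega$. By Straszewicz's theorem these are dense in the set of extreme points, so $\beta$ is a Clifford element.
\end{proof}

If $\beta$ is a Clifford element, then $V$ is the sum of the eigenspaces of $\beta$, and $\overline C$ is the sum of its intersections with them. It follows that $|\beta|_x$ does not depend on $x$. Since $\Gamma$ is discrete we can make the following choice.

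\medskip
{\em Fix $\epsilon\in(0,\epsilon_0]$ smaller than the size of every non-trivial Clifford element of $\Gamma$. If there are none, take $\epsilon=\epsilon_0$.}
\medskip

A quantity is {\em uniformly bounded} if it has a bound depending only on $n$ and $\epsilon$.

\begin{proposition}[leaving the thin part]\label{escape}
There is a set $\Ecal\subset\Omega$ of measure zero with the following property. Suppose $x\notin\Ecal$ and $0<\eta\le\epsilon$. Then there are points $y_0,\dots,y_k=x$ of $\Omega$ such that
$$s(y_0)\ge\eta/3,\qquad y_{i+1}=e^{t_i\beta_i}y_i,$$
where $t_i>0$, and $\beta_i\in\Gamma$ has size less than $\eta$ both at $y_i$ and at $x$.
\end{proposition}
\begin{proof}
Suppose $\beta\in\Gamma$ is not a Clifford element and $\delta>0$ is rational. Let $E=E(\beta,\delta)$ be the set of $x$ such that, for all $t\ge0$, the point $x_t=e^{-t\beta}x$ lies in $C$ and satisfies $|\beta|_{x_t}\le\epsilon$ and $s(x_t)\ge\delta$. This Borel set is invariant under the centralizer $Z$ of $\beta$ in $\Gamma$. By (\ref{thick}) there is a bound on the number of conjugates of $\beta$ that have size at most $\epsilon$ at a point of $E$. So the fibers of $E/Z\to M$ have bounded cardinality, and $\vol(E/Z)<\infty$. Now $e^\beta$ commutes with $Z$, and $E\subset e^\beta E$. By (\ref{shrink}) this forces $\vol(E)=0$.

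The matrices $e^{t\beta}$, with $t$ rational and $\beta\in\Gamma$, generate a countable group. Let $\Ecal$ consist of the points of $\Omega$ that lie in a translate, under this group, of some $E(\beta,\delta)$.

Suppose $x\notin\Ecal$ and $\sigma=s(x)<\eta/3$. Choose $\beta$ with $|\beta|_x=\sigma$. It is not a Clifford element. Let $[0,T)$ be the maximal interval on which $x_t=e^{-t\beta}x$ lies in $C$ and $|\beta|_{x_t}<3\sigma$.

\medskip
{\bf Claim.} If $t<T$ and $|\gamma|_{x_t}\le\epsilon$, then $|\gamma|_x\le|\gamma|_{x_t}$.
\medskip

Since $x=e^{t\beta}x_t$, by (\ref{mono}) it is enough to show that $\gamma$ commutes with $\beta$. If not, then (\ref{comm}) gives $u\ne1$ that commutes with $\beta$ and has $|u|_{x_t}\le3\sigma/10$. Then $|u|_x<\sigma$ by (\ref{mono}), which contradicts $s(x)=\sigma$. This proves the claim.

In particular $s(x_t)\ge\sigma$ for $t<T$. Since $x\notin\Ecal$, it follows that $T<\infty$. The velocity of $x_t$ has norm $\|\beta x_t\|_{x_t}\le e$. Hence $x_t\ge e^{-et}x$, and $x_T\in C$. Therefore $|\beta|_{x_T}=3\sigma$. Choose a rational $t<T$ with $|\beta|_{x_t}>2\sigma$. Then $x_t\notin\Ecal$, so we may replace $x$ by $x_t$ and repeat.

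Consider the finite set of non-trivial elements of size less than $\eta/3$. By the claim, at each step no element joins this set and no member shrinks. One member at least doubles in size. So after finitely many steps the set is empty. List the points obtained in reverse order. Then $|\beta_i|_{y_i}<\eta$ by construction, and $|\beta_i|_x<\eta$ by the claim.
\end{proof}

\section{Algebras of small elements}

For $S\subset\Gamma$ let $\RR[S]$ be the unital subalgebra of $\End V$ generated by $S$. From now on an {\em algebra} means a commutative one of this form. Its centralizer and normalizer in $\Gamma$ are written $Z(\Acal)$ and $N(\Acal)$.

Let $\Pcal_\Acal$ be the commutative semigroup of positive maps generated by the $e^{t\beta}$ with $t\ge0$ and $\beta\in\Gamma\cap\Acal$. Define
\begin{align*}
S_\eta(\Acal,x)&=\{\gamma\in Z(\Acal):\ |\gamma|_{px}<\eta\ \text{ for some }p\in\Pcal_\Acal\},\\
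d_\Acal(x,y)&=\inf\{d(px,qy):\ p,q\in\Pcal_\Acal\}.
\end{align*}
For the algebra $\RR$ of scalars these are the set of elements of size less than $\eta$ at $x$, and the metric $d$. By (\ref{mono}), if $|\gamma|_{px}<\eta$ and $\gamma\in Z(\Acal)$, then $|\gamma|_{qpx}<\eta$ for all $q\in\Pcal_\Acal$. So a single $p$ serves for any finite number of elements. If $\Acal\subset\Bcal$, then $d_\Bcal\le d_\Acal$ and
\begin{equation}\label{enlarge}
S_\eta(\Acal,x)\cap Z(\Bcal)\subset S_\eta(\Bcal,x).\tag{$*$}
\end{equation}

\begin{lemma}\label{pseudo}
The function $d_\Acal$ is an $N(\Acal)$-invariant pseudometric on $\Omega$. Moreover:
\begin{enumerate}
\item the cardinality of a $\rho$-separated subset of an open $d_\Acal$-ball of radius $1$ is bounded in terms of $n$ and $\rho$;
\item if $d_\Acal(x,y)<1$ and $\eta\le\epsilon$, then $S_\eta(\Acal,x)\subset S_{K\eta}(\Acal,y)$.
\end{enumerate}
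\end{lemma}
\begin{proof}
Invariance is clear. The triangle inequality follows from
$$d(p'px,qq'z)\le d(px,qy)+d(p'y,q'z).$$
Suppose $d(p_ix,q_iy_i)<1$ for $i=1,\dots,k$. Then the points $(\prod_{l\ne i}p_l)q_iy_i$ lie within distance $1$ of $(\prod_lp_l)x$. They are $\rho$-separated for $d$ if the $y_i$ are $\rho$-separated for $d_\Acal$. This gives (1).

If $d(px,qy)<1$ and $\gamma\in Z(\Acal)$ has size less than $\eta$ at $p'x$, then it has size less than $\eta$ at $p'px$. By (\ref{comm}) it has size less than $K\eta$ at $p'qy$. This gives (2).
\end{proof}

\begin{definition}
An algebra $\Bcal$ is
\begin{itemize}
\item {\em $\eta$-accessible from $x$} if $\Bcal=\RR[\beta_1,\dots,\beta_k]$ for some $k\ge0$, where each $\beta_i$ lies in $S_\eta(\RR[\beta_1,\dots,\beta_{i-1}],x)$;
\item {\em $\eta$-closed at $x$} if $S_\eta(\Bcal,x)\subset\Bcal$;
\item {\em admissible} if only finitely many $\gamma\in\Gamma\cap\Bcal$ have $r(\gamma)<\epsilon/2$.
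\end{itemize}
\end{definition}

Accessibility is an open condition on $x$. A subalgebra of an admissible algebra is admissible. If $\Bcal$ is admissible, then the group $\Gamma\cap\Bcal$ contains no non-trivial unipotent, and $r$ has a positive lower bound on its non-trivial elements.

The next lemma shows that the order in which small elements are adjoined does not matter.

\begin{lemma}\label{confluence}
Suppose $\eta\le\epsilon$, and $\Bcal$ is admissible, $2\epsilon$-accessible from $x$, and $\eta$-closed at $x$. Then $S_\eta(\Acal,x)\subset\Bcal$ for every algebra $\Acal\subset\Bcal$. Hence $\Bcal$ contains every algebra that is $\eta$-accessible from $x$.
\end{lemma}
\begin{proof}
Let $\beta_1,\dots,\beta_k$ be as in the definition of $2\epsilon$-accessible. Let $\Ccal_i\subset\Bcal$ be generated by $\Acal$ and $\beta_1,\dots,\beta_i$. We prove $S_\eta(\Ccal_i,x)\subset\Bcal$ by downward induction on $i$. The case $i=k$ is the hypothesis, and the case $i=0$ is the conclusion.

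Suppose it holds for $i$, and $\gamma\in S_\eta(\Ccal_{i-1},x)$. If $\gamma$ commutes with $\beta_i$, then $\gamma\in S_\eta(\Ccal_i,x)\subset\Bcal$ by \eqref{enlarge}.

Suppose it does not. By \eqref{enlarge} we have $\beta_i\in S_{2\epsilon}(\Ccal_{i-1},x)$. So there is $p\in\Pcal_{\Ccal_{i-1}}$ with $|\gamma|_{px}<\eta$ and $|\beta_i|_{px}<2\epsilon$. Apply (\ref{comm}) at $px$ with $\Gamma'=Z(\Ccal_{i-1})$. This gives a unipotent $u\ne1$ in $S_\eta(\Ccal_{i-1},x)$ that commutes with $\beta_i$. By the first case $u\in\Bcal$, which contradicts admissibility.

The last statement follows by adjoining one generator at a time.
\end{proof}

Set $J=(n+1)^2$, and $\eta_j=K^{-2j}\epsilon/2$ for $0\le j\le J$. For $1\le j\le J$ and admissible $\Bcal$ define
$$X_j(\Bcal)=\{x\in\Omega:\ \Bcal\text{ is $\eta_j$-accessible from $x$ and $K\eta_j$-closed at }x\}.$$
Let $W_j(\Bcal)$ be the interior of $X_j(\Bcal)$, and let $W$ be the union of all the $W_j(\Bcal)$. Then $W$ is open and $\Gamma$-invariant.

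\begin{lemma}\label{unique}
Suppose $x\in X_j(\Bcal)$.
\begin{enumerate}
\item Every element of $\Gamma$ of size less than $\eta_j$ at $x$ lies in $\Bcal$.
\item If $x\in X_{j'}(\Bcal')$ with $j'\le j$, then $\Bcal\subset\Bcal'$.
\item If $y\in X_j(\Bcal')$, and $d_\Acal(x,y)<1$ for some algebra $\Acal\subset\Bcal\cap\Bcal'$, then $\Bcal=\Bcal'$.
\item If $x\notin\Ecal$, then there is $y\in X_j(\Bcal)$ with $s(y)\ge\eta_J/3$ and $d_\Bcal(x,y)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) are cases of (\ref{confluence}).

For (3), let $\beta_1,\dots,\beta_k$ show that $\Bcal'$ is $\eta_j$-accessible from $y$. Suppose $\beta_1,\dots,\beta_{i-1}\in\Bcal$, and let $\Ccal\subset\Bcal\cap\Bcal'$ be generated by these and $\Acal$. Then $d_\Ccal(x,y)<1$. By \eqref{enlarge}, (\ref{pseudo}) and (\ref{confluence}),
$$\beta_i\in S_{\eta_j}(\Ccal,y)\subset S_{K\eta_j}(\Ccal,x)\subset\Bcal.$$
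So $\Bcal'\subset\Bcal$, and equality follows by symmetry.

For (4), apply (\ref{escape}) with $\eta=\eta_j$ and set $y=y_0$. The elements $\beta_i$ given there lie in $\Bcal$ by (1). Thus $x=py$ with $p\in\Pcal_\Bcal$. Hence $d_\Bcal(x,y)=0$ and $S_{K\eta_j}(\Bcal,y)=S_{K\eta_j}(\Bcal,x)$. To see that $\Bcal$ is $\eta_j$-accessible from $y$, first adjoin the $\beta_i$ in order, and then adjoin the generators that show it is $\eta_j$-accessible from $x$.
\end{proof}

We also need a Margulis lemma for $d_\Bcal$.

\begin{lemma}\label{solvable}
There is $\rho=\rho(n,\epsilon)\in(0,1/4)$ such that, for $x\in X_j(\Bcal)$, the group
$$G(\Bcal,x)=\langle\,\gamma\in N(\Bcal):\ d_\Bcal(x,\gamma x)<4\rho\,\rangle$$
is virtually solvable.
\end{lemma}
\begin{proof}
The finite set $\{\gamma\in\Gamma\cap\Bcal:r(\gamma)<\epsilon/2\}$ generates $\Bcal$ and is normalized by $N(\Bcal)$. So $N(\Bcal)/Z(\Bcal)$ is a finite subgroup of $\GL(\Bcal)$. By Jordan's theorem there is $m=m(n)$ with $[g^m,h^m]\in Z(\Bcal)$ for all $g,h\in N(\Bcal)$.

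By (\ref{box}) and the pigeonhole principle there is $k=k(n,\epsilon)$ with the following property. If $\gamma\in\Gamma$ and $d(z,\gamma z)\le1/k$, then one of $\gamma,\dots,\gamma^k$ has size less than $\eta_J$ at $z$.

Suppose $v,w\in Z(\Bcal)$ each move $x$ a $d_\Bcal$-distance less than $t=1/(4k)$. Choose elements of $\Pcal_\Bcal$ with $d(px,vqx)<t$ and $d(p'x,wq'x)<t$, and set $z=qq'x$. Then $vwz$ and $wvz$ are both within $2t$ of $pp'x$. So $[v,w]$ moves $z$ less than $1/k$. Since $\Bcal$ is $\eta_J$-closed at $x$, it follows that $[v,w]^{k!}\in\Bcal$, and this element commutes with $v$. Consider the word
$$\omega(g_1,g_2,g_3,g_4)=\bigl[[v,w]^{k!},v\bigr],\qquad v=[g_1^m,g_2^m],\quad w=[g_3^m,g_4^m].$$
It is non-trivial in the free group. We have shown that it takes the value $1$ whenever each $g_i\in N(\Bcal)$ moves $x$ a $d_\Bcal$-distance less than $t/(4m)$.

We now use the escape argument of \cite{EMO}. Let $\Fcal$ be the space of functions on $\GL(V)^4$ that are polynomials in the entries of the $g_i^{\pm1}$, of degree at most the length of $\omega$. It is invariant under left translation. Set $L=\dim\Fcal$ and choose $\rho$ with $4\rho L<t/(4m)$.

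Let $S$ be the set of quadruples of the given generators of $G=G(\Bcal,x)$. It is symmetric, contains $1$, and generates $G^4$. Let $\Fcal_i\subset\Fcal$ consist of the functions that vanish on all products of $i$ elements of $S$. Then $f\in\Fcal_{i+1}$ if and only if all the translates of $f$ by $S$ lie in $\Fcal_i$. So the decreasing sequence $\Fcal_i$ is constant after its first repetition, and hence for $i\ge L$. The entries of $\omega-1$ lie in $\Fcal_L$, so they vanish on $G^4$. Thus $G$ has no non-abelian free subgroup, and it is virtually solvable by the Tits alternative \cite{Tits}.
\end{proof}

\begin{proposition}[counting]\label{count}
There is $c=c(n,\epsilon)$ such that the following hold.
\begin{enumerate}
\item The function $s$ has a positive lower bound on $W$.
\item There is a continuous $\Gamma$-equivariant map from $W$ to a simplicial complex $\Ncal$ with at most $c\cdot\vol(M)$ orbits of simplices. The stabilizer of each simplex is virtually solvable and fixes it pointwise.
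\end{enumerate}
\end{proposition}
\begin{proof}
Consider triples $(j,\Bcal,x)$ with $x\in W_j(\Bcal)\setminus\Ecal$. Say that $(j,\Bcal,x)$ and $(j',\Bcal',x')$ are {\em near} if $j=j'$ and there is $g\in\Gamma$ with $g\Bcal'g^{-1}=\Bcal$ and $d_\Bcal(x,gx')<\rho$.

To each triple (\ref{unique})(4) assigns a point $y$ with $s(y)\ge\eta_J/3$. Suppose two triples have the same $j$, and their points satisfy $d(y,gy')<\rho$ for some $g\in\Gamma$. Then $g\Bcal'g^{-1}=\Bcal$ by (\ref{unique})(3) with $\Acal=\RR$, and the triples are near. By (\ref{thick}), a family of triples no two of which are near has at most $c'\cdot\vol(M)$ members, where $c'=c'(n,\epsilon)$. Let $(j_i,\Bcal_i,x_i)$ be a maximal such family.

If $W_j(\Bcal)\ne\emptyset$, then $\Bcal$ is conjugate to one of the finitely many $\Bcal_i$. So there is one positive lower bound for $r$ on the non-trivial elements of all these groups $\Gamma\cap\Bcal$. With (\ref{unique})(1) this proves (1).

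Set $G_i=G(\Bcal_i,x_i)$ and
$$U_i=\{x\in W_{j_i}(\Bcal_i):\ d_{\Bcal_i}(x,hx_i)<2\rho\ \text{ for some }h\in G_i\}.$$
The open sets $gU_i$, indexed by pairs $(i,gG_i)$, cover $W$, because the family is maximal and $\Ecal$ has no interior. Let $\Ncal$ be the nerve of this cover. Say that the vertex $(i,gG_i)$ has {\em level} $j_i$, {\em algebra} $g\Bcal_ig^{-1}$, and {\em centers} the points of $gG_ix_i$.

Suppose two distinct vertices have the same level and the same algebra $\Bcal$. If their indices $i$ differ, then their centers are at $d_\Bcal$-distance at least $\rho$, by the choice of the family. If the indices agree, then the distance is at least $4\rho$, by the definition of $G_i$.

By (\ref{unique})(3), sets of the same level that meet have the same algebra. So for fixed $i$ the sets $gU_i$ are pairwise disjoint. Hence the stabilizer of a simplex fixes its vertices. It lies in a conjugate of some $G_i$, so it is virtually solvable by (\ref{solvable}). A partition of unity on $W/\Gamma$, subordinate to the images of the $U_i$, gives the equivariant map $W\to\Ncal$.

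It remains to count simplices. Given a simplex, choose a vertex of greatest level. After translating, this vertex is $(i,G_i)$, and the sets of the simplex have a common point in
$$D_i=\{x\in W_{j_i}(\Bcal_i):\ d_{\Bcal_i}(x,x_i)<2\rho\}.$$
So it is enough to show, for each $j\le j_i$, that the number of vertices of level $j$ whose sets meet $D_i$ is uniformly bounded. By (\ref{unique})(2) their algebras contain $\Bcal_i$. Since $4\rho<1$, by (\ref{unique})(3) with $\Acal=\Bcal_i$ they all have the same algebra $\Bcal$. Each of them has a center within $d_\Bcal$-distance $4\rho$ of $x_i$, and these centers are $\rho$-separated. The bound now follows from (\ref{pseudo}).
\end{proof}

\section{Ends of properly convex orbifolds}

Define the finite sets
$$\Sigma(x)=\{\gamma\ne1:|\gamma|_x<\epsilon\},\qquad \overline\Sigma(x)=\{\gamma\ne1:|\gamma|_x\le\epsilon\}.$$
If $y$ is close to $x$, then $\Sigma(x)\subset\Sigma(y)$ and $\overline\Sigma(y)\subset\overline\Sigma(x)$. So for $1\ne\beta\in\Gamma$ the set
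$$O_\beta=\{x\in\Omega:\ \beta\in\RR[\Sigma(x)]\ \text{ and $\beta$ commutes with }\overline\Sigma(x)\}$$
is open.

For each $\beta$ choose countably many smooth functions $\psi\ge0$, with compact support in $O_\beta$, such that the sets $\{\psi>0\}$ cover $O_\beta$. Each gives a locally finite sum $\sum_{g\in\Gamma}\psi(g^{-1}x)\,g\beta g^{-1}$. Add all these sums, with positive weights that decrease fast enough. The result is a smooth map
$$B:\Omega\to\End V,\qquad B(x)=\sum_{\beta\ne1}\chi_\beta(x)\,\beta,\qquad \sum_{\beta\ne1}\chi_\beta(x)\|\beta\|_x\le1.$$
Here $\chi_\beta\ge0$ is continuous, is positive exactly on $O_\beta$, and satisfies $\chi_{g\beta g^{-1}}(gx)=\chi_\beta(x)$.

The equation $\dot x=B(x)x$ on $C$ defines a smooth $\Gamma$-invariant vector field on $\Omega$. It has bounded speed for $d$, so it has a complete flow $\phi_t$. We also write $x(t)=\phi_t(x)$.

\begin{lemma}\label{decrease}
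If $\gamma\in\Sigma(x)$, then $|\gamma|_{x(t)}$ is non-increasing for $t\ge0$. The function $s$ is non-increasing along every orbit.
\end{lemma}
\begin{proof}
Suppose $\gamma\in\Sigma(x(t))$ for $a\le t\le b$. Then $x(b)=A(b)x(a)$, where $\dot A=B(x(t))A$ and $A(a)=1$. Each $B(x(t))$ preserves $\overline C$ and commutes with $\gamma$. Picard iteration shows that $A(b)$ is positive and commutes with $\gamma$. The first statement now follows from (\ref{mono}). It implies the second, because $B=0$ wherever $s\ge\epsilon$.
\end{proof}

Let $\core$ be the set of $x$ whose forward orbit has relatively compact image in $M$. By (\ref{thick}) this means that $s(x(t))$ does not tend to $0$. The set $\core$ is invariant under $\Gamma$ and under the flow.

\begin{lemma}\label{bounded}
If $x\in\core$, then there is an admissible algebra $\Bcal$ that is $2\epsilon$-accessible from $x$ and $\epsilon$-closed at $x$.
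\end{lemma}
\begin{proof}
The sets $\Sigma(x(t))$ increase with $t$, and have bounded cardinality by (\ref{thick}). So they equal a fixed set $\Sigma$ for $t\ge t_0$, where $t_0\ge0$. Set $\Bcal=\RR[\Sigma]$, which we do not yet know is commutative. For $t\ge t_0$, every $\beta$ with $\chi_\beta(x(t))>0$ lies in the center of $\Bcal$. Hence
$$x(t)=\exp\Bigl(\sum_\beta\tau_\beta(t)\,\beta\Bigr)x(t_0),\qquad \tau_\beta(t)=\int_{t_0}^t\chi_\beta(x(a))\,da.$$

Choose $t_k\to\infty$ and $g_k\in\Gamma$ with $g_kx(t_k)\to z\in\Omega$. Only finitely many elements have size less than $\epsilon$ somewhere near $z$. So, after taking a subsequence, $\beta'=g_k\beta g_k^{-1}$ is independent of $k$ for $\beta\in\Sigma$, and hence for all $\beta\in\Bcal$. By (\ref{decrease}) the map $\beta\mapsto\beta'$ sends $\Sigma$ into $\Sigma(z)$. It is onto, because $\Sigma(z)\subset\Sigma(g_kx(t_k))$ for large $k$. The flow has bounded speed and $\chi_{\beta'}$ is continuous. Therefore, for $1\ne\beta\in\Gamma\cap\Bcal$,
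$$z\in O_{\beta'}\quad\Longrightarrow\quad\tau_\beta(t)\to\infty.$$

Suppose two elements of $\overline\Sigma(z)$ do not commute. By (\ref{comm}) there is a unipotent $u\in\Sigma$ such that $u'$ commutes with $\overline\Sigma(z)$. Then $z\in O_{u'}$, so $\tau_u(t)\to\infty$. By (\ref{mono}) and (\ref{poisson}) it follows that $|u|_{x(t)}\to0$, which contradicts $x\in\core$.

Thus $\overline\Sigma(z)$ is commutative. So $\Bcal$ is commutative, and $\tau_\beta(t)\to\infty$ for every non-trivial $\beta\in\Gamma\cap\Bcal$. Since $\Sigma(x(t))\subset\Sigma$ for all $t\ge0$, the formula for $x(t)$ now holds with $0$ in place of $t_0$.

Suppose $\gamma\in Z(\Bcal)$ and $|\gamma|_{px}<\epsilon$ with $p\in\Pcal_\Bcal$. For large $t$ the formula gives $x(t)=Apx$, where $A\in\Bcal$ is positive. By (\ref{mono}) we have $|\gamma|_{x(t)}<\epsilon$. Hence $S_\epsilon(\Bcal,x)\subset\Sigma\cup\{1\}$, so $\Bcal$ is $\epsilon$-closed at $x$. By (\ref{poisson}) this finite set contains every $\gamma\in\Gamma\cap\Bcal$ with $r(\gamma)<\epsilon/2$. So $\Bcal$ is admissible.

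For $\gamma\in\Sigma$ let $t_\gamma=\inf\{t\ge0:\gamma\in\Sigma(x(t))\}$. List $\Sigma$ as $\beta_1,\dots,\beta_k$ in order of non-decreasing $t_\gamma$. Then $\beta_i$ has size at most $\epsilon$ at $x(t_{\beta_i})$. By the formula this point is in the closure of $\Pcal_\Acal x$, where $\Acal=\RR[\beta_1,\dots,\beta_{i-1}]$. So $\Bcal$ is $2\epsilon$-accessible from $x$.
\end{proof}

\begin{proposition}\label{corecompact}
The set $\core$ is contained in $W$, and $\core/\Gamma$ is compact.
\end{proposition}
\begin{proof}
Take $x\in\core$ and $\Bcal$ as in (\ref{bounded}). By (\ref{confluence}) all the algebras that are $\eta_j$-accessible from $x$ lie in $\Bcal$. So they commute and are admissible. By \eqref{enlarge} any two of them generate another. Hence there is a largest one, $\Acal_j$, and by maximality it is $\eta_j$-closed at $x$.

Now $\Acal_0\supset\Acal_1\supset\dots\supset\Acal_J$, and the dimensions lie between $1$ and $J$. So $\Acal_{j-1}=\Acal_j$ for some $j\ge1$. If $y$ is close to $x$, then $\Acal_j$ is $\eta_j$-accessible from $y$, and by (\ref{pseudo})
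$$S_{K\eta_j}(\Acal_j,y)\subset S_{\eta_{j-1}}(\Acal_{j-1},x)\subset\Acal_j.$$
Thus $x\in W_j(\Acal_j)$.

By (\ref{count}) there is $\delta>0$ with $s\ge\delta$ on $\core$. Hence $\core$ is the set of $x$ such that $s(x(t))\ge\delta$ for all $t$. This set is closed, so $\core/\Gamma$ is compact by (\ref{thick}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
Let $\delta$ be as above. Set $\Omega'=\Omega\setminus\core$ and $M'=\Omega'/\Gamma$. If $M'$ is empty then $M$ is compact, and we set $\Omega_0=\Omega$. So assume it is not.

Along each forward orbit in $M'$ the function $s$ decreases to $0$. By Dini's theorem it does so uniformly on compact sets. Hence for compact $L\subset M'$ we have $\phi_t(L)\cap L=\emptyset$ when $|t|$ is large, so the flow on $M'$ is proper.

By (\ref{decrease}) and (\ref{thick}) each backward orbit stays in a compact subset of $M$. Its limit set is compact and invariant, so it lies in $\core/\Gamma$, where $s\ge\delta$. Thus every orbit in $M'$ meets the compact set $\{s=\delta/2\}\subset M'$.

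Choose a smooth $\Gamma$-invariant function $\psi\ge0$ on $\Omega'$ that has compact support in $M'$ and is positive on this set. Define
$$f(x)=-\int_\RR t\,\psi(x(t))\,dt\Big/\int_\RR\psi(x(t))\,dt.$$
Then $f:\Omega'\to\RR$ is smooth and $\Gamma$-invariant, and $f(x(t))=f(x)+t$. So $H=f^{-1}(0)$ is a smooth hypersurface, and the flow gives an equivariant diffeomorphism $H\times\RR\to\Omega'$. The quotient $H/\Gamma$ is compact, being a continuous image of $\{s=\delta/2\}$. The set $H\times[0,\infty)$ is closed in $\Omega$, since $s\to0$ uniformly along it.

Set $\Omega_0=\Omega\setminus(H\times(0,\infty))$. It is a closed invariant submanifold with boundary $H$, and on it $s\ge\min\{\delta,\min_Hs\}$. So $M_0=\Omega_0/\Gamma$ is a compact orbifold. Now $M$ is obtained by attaching the collar $\partial M_0\times[0,\infty)$ to $M_0$, so $M$ is diffeomorphic to the interior of $M_0$.

Finally $\Gamma$ acts properly and cocompactly on the contractible manifold $\Omega_0$, so it is finitely presented.
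\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Here $\epsilon=\epsilon_0$, so all uniform bounds depend only on $n$.

The compact sets $\phi_{-t}(M_0)$ decrease with $t$, and their intersection is $\core/\Gamma$. So $\phi_{-t}(\Omega_0)\subset W$ for large $t$. Collapsing the collar, and then applying $\phi_{-t}$ and (\ref{count}), gives continuous equivariant maps
$$\Omega\longrightarrow\Omega_0\longrightarrow W\longrightarrow\Ncal.$$

Let $\Gamma_\sigma$ be the stabilizer of a simplex $\sigma$ of $\Ncal$. We use two classical facts. A virtually solvable subgroup of $\GL(n+1,\mathbb C)$ has a triangularizable normal subgroup whose index is bounded in terms of $n$ \cite[Chapters 3 and 10]{Weh}. A discrete subgroup of a connected solvable Lie group has a subnormal series with cyclic factors, whose length is bounded in terms of the dimension \cite[Chapter III]{Rag}. It follows that $\Gamma_\sigma$ has a uniformly bounded number of generators. By the Hochschild--Serre spectral sequence, $\dim H_q(\Gamma_\sigma;\FF)$ is also uniformly bounded for $q\le n$.

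The component of $\Ncal$ that contains the image of $\Omega$ is $\Gamma$-invariant. A group that acts without inversions on a connected graph is generated by one stabilizer from each orbit of vertices, together with at most one element for each orbit of edges. With (\ref{count}) this proves (1).

Since $\Omega$ is contractible, the composition in equivariant homology
$$H_i^\Gamma(\Omega;\FF)\longrightarrow H_i^\Gamma(\Ncal;\FF)\longrightarrow H_i(\Gamma;\FF)$$
is an isomorphism. The spectral sequence of the action on $\Ncal$, see \cite[VII.7]{Brown}, now gives
$$\dim H_i(\Gamma;\FF)\le\dim H_i^\Gamma(\Ncal;\FF)\le\sum_\sigma\dim H_{i-\dim\sigma}(\Gamma_\sigma;\FF),$$
where the sum is over orbits of simplices. With (\ref{count}) this proves (2).

The case $i=0$ gives $\vol(M)\ge1/c$. By (\ref{escape}) there is $y$ with $s(y)\ge\epsilon_0/3$. By (\ref{thick}) at most $k=k(n)$ elements of $\Gamma$ move $y$ a distance at most $1$. If $d(y,\gamma y)\le1/k$, then $1,\gamma,\dots,\gamma^k$ are all among these, so $\gamma$ has finite order. Thus if $\Gamma$ is torsion-free, the ball of radius $1/(2k)$ about $y$ embeds in $M$. This proves (3).
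\end{proof}

\end{document}
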